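\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\proof}{\noindent{\sc Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1.} {\it #2.}}

\begin{document}
\title{Blow-up rate and mass concentration for the\\ degenerate Keller-Segel system in dimensions $n\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We describe the blowup of radial solutions of the parabolic-elliptic Keller-Segel system with diffusion $\Delta u^m$ in $\R^n$, $n\ge3$. For the mass-critical exponent $m=2-2/n$, a threshold mass $M_c$ separates global existence from blowup, as $8\pi$ does in the plane. The blowup rate and the amount of mass that collapses have remained open.

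We prove that every radial blowup is of type~I and produces a Dirac mass strictly larger than $M_c$. For nonincreasing data, this mass lies in a bounded interval $(M_c,M^*]$, and the solution is asymptotic to the unique nonincreasing self-similar solution that carries it. The planar mechanism, with its type~II rate and quantized mass, therefore never occurs for radial solutions. For $1<m<2-2/n$ and nonincreasing data, we obtain the bound $u\le C|x|^{-2/(2-m)}$, whose exponent is optimal and which excludes a Dirac mass.
\end{abstract}

\section{Introduction and main results}

Let $n\ge3$ and $1<m\le m_c:=2-2/n$. This paper deals with the system
\begin{equation}\label{KS}
\left\{\begin{array}{ll}
u_t=\Delta u^m-\nabla\cdot(u\nabla v),& x\in\R^n,\ t>0,\\
0=\Delta v+u,& x\in\R^n,\ t>0,\\
u(x,0)=u_0(x),& x\in\R^n,
\end{array}\right.
\end{equation}
where $v$ is the Newtonian potential of $u$. The initial data are always such that
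\begin{equation}\label{i0}
u_0\ge0 \hbox{ is radial},\quad u_0\not\equiv0,\quad u_0\in L^\infty(\R^n),\quad (1+|x|^2)u_0\in L^1(\R^n).
\end{equation}
For some of the results we also require that
\begin{equation}\label{i1}
u_0\hbox{ is nonincreasing in }|x|.
\end{equation}
System (\ref{KS}) models chemotactic cells that resist crowding, as well as an overdamped self-gravitating polytropic gas. It has a unique maximal weak solution (Proposition~\ref{wp}), whose existence time we call $T$. If $T<\infty$, the solution blows up. The blowup is of type~I if $(T-t)\|u(t)\|_\infty$ stays bounded, and of type~II otherwise.

We are mainly interested in $m=m_c$. In this case (\ref{KS}) is invariant under the mass-preserving scaling
\begin{equation}\label{scal}
u_\lambda(x,t)=\lambda u(\lambda^{1/n}x,\lambda t),
\end{equation}
so it is the higher-dimensional counterpart of the classical planar system. Its radial, compactly supported steady states are the Lane-Emden polytropes, which all have the same mass $M_c$. Blanchet, Carrillo and Lauren\c cot \cite{BCL} showed that solutions of mass at most $M_c$ are global. Bedrossian and Kim \cite{BK} showed that radial solutions of larger mass blow up.

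Two different descriptions of this blowup have been put forward. In the plane, with linear diffusion, radial blowup is of type~II: a steady state shrinks to a point, and exactly the critical mass $8\pi$ collapses (see \cite{HV}, \cite{NS}, \cite{BC}). The formal and numerical studies \cite{CS}, \cite{YB} point to a similar concentration of a fixed mass for critical nonlinear diffusion. On the other hand, (\ref{KS}) with $m=m_c$ has self-similar solutions
\begin{equation}\label{ss}
u(x,t)=\frac1{T-t}\,U\Bigl(\frac{x}{(T-t)^{1/n}}\Bigr),\qquad
\nabla U^m=U\Bigl(\nabla V+\frac yn\Bigr),
\end{equation}
where $V$ is the Newtonian potential of $U=U(y)$. Their masses fill an interval (see \cite{BL}, \cite{SV}). To our knowledge, neither the rate nor the collapsed mass has been determined for general radial solutions, even under (\ref{i1}).

We show that the second description is the right one. Our first result needs no monotonicity and no restriction on the mass.

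\begin{theo}\label{thA}
Let $m=m_c$, let $u_0$ satisfy (\ref{i0}), and assume $T<\infty$.

(i) The blowup is of type~I: there is $C>0$ such that
$$1\le (T-t)\|u(t)\|_\infty\le C,\qquad 0\le t<T.$$

(ii) As $t\to T$, $u(t)$ converges weakly-$*$ to a finite measure $\nu$, and
$$M_T:=\nu(\{0\})>M_c.$$
\end{theo}

By a {\it profile} we mean a nontrivial, bounded, compactly supported, radial and nonincreasing solution $U\ge0$ of the second equation in (\ref{ss}). Our second result identifies the singularity for nonincreasing data.

\begin{theo}\label{thB}
Let $m=m_c$.

(i) There is $M^*=M^*(n)\in(M_c,\infty)$ such that a profile of mass $M$ exists if and only if $M_c<M\le M^*$. This profile is unique.

(ii) Let $u_0$ satisfy (\ref{i0}), (\ref{i1}), and assume $T<\infty$. Then $M_c<M_T\le M^*$. If $U$ is the profile of mass $M_T$, then
\begin{equation}\label{cv1}
\lim_{t\to T}\,(T-t)\,u\bigl((T-t)^{1/n}y,t\bigr)=U(y)\quad\hbox{uniformly in }y\in\R^n.
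\end{equation}
Moreover, $\nu=M_T\delta_0+u_T$ with $u_T\in L^1(\R^n)$, and
\begin{equation}\label{cv2}
u(x,t)-\frac1{T-t}\,U\Bigl(\frac{x}{(T-t)^{1/n}}\Bigr)\to u_T\quad\hbox{in $L^1(\R^n)$, as $t\to T$.}
\end{equation}
\end{theo}

Our third result shows that, for nonincreasing data, a Dirac mass at the blowup time is specific to the critical exponent.

\begin{theo}\label{thC}
Let $1<m<m_c$, let $u_0$ satisfy (\ref{i0}), (\ref{i1}), and assume $T<\infty$. There is $K>0$ such that
\begin{equation}\label{upper}
u(x,t)\le\bigl(u(0,t)^{m-2}+K|x|^2\bigr)^{-1/(2-m)},\qquad x\in\R^n,\ T/2\le t<T.
\end{equation}
As $t\to T$, $u(t)$ converges in $L^1_{loc}(\R^n)$ to a function $u_T\le C|x|^{-2/(2-m)}$.
\end{theo}

\section{Remarks and discussion}

(i) The solutions (\ref{ss}) show that every value $M_T\in(M_c,M^*]$ occurs. By Theorem~\ref{thB}, a nonincreasing solution of mass larger than $M^*$ never collapses entirely at time $T$, however concentrated it is initially.

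\smallskip
(ii) The method for Theorem~\ref{thC} comes from Souplet and Winkler \cite{SW}, who treated $m=1$ (see \cite{BZ}, \cite{ChS} for later refinements in that case). They pass to the averaged mass $w$ defined in (\ref{defw}) below, show that $J=w_r+\eps rw^2$ has a sign, and integrate this information from the center. Such functions go back to Friedman and McLeod \cite{FM}. The decisive point in \cite{SW} is that the two terms of $J$ have the same scaling. For (\ref{KS}), the corresponding functions are
\begin{equation}\label{Jgen}
J=w_r+\frac wr\,G\bigl(r^2w^{2-m}\bigr).
\end{equation}
Theorem~\ref{thC} follows from $J\le0$ with a linear $G$, by an argument close to that of \cite{SW}.

When $m=m_c$, the argument of $G$ is a power of the mass $r^nw$, and the bound $u\le C|x|^{-n}$ is already a consequence of mass conservation. We prove instead the opposite inequality $J\ge0$ where $w$ is large, with $G$ taken from a profile close to a steady state. It expresses that a high density near the center drags a supercritical mass along with it.

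\smallskip
(iii) In integrated form, $J\ge0$ is a one-intersection property. The use of such properties to bound blowup rates goes back to Galaktionov and Posashkov (see \cite{GP}, \cite{Gal}). Comparison of mass functions for (\ref{KS}) was developed in \cite{KY} and used in \cite{BK}. Our Lyapunov functional is in the spirit of \cite{GK}.

\smallskip
(iv) The profile equation appears in the collapse model of Goldreich and Weber \cite{GW}. The existence of profiles, and the boundedness of their masses, are due to \cite{BL} (see also \cite{SV}). What we need in addition is that the mass determines the profile. We prove this by combining a Pohozaev identity with the linearized equation, a device borrowed from the uniqueness theory of radial solutions (see e.g.\ \cite{OS}).

\smallskip
(v) The exponent in Theorem~\ref{thC} cannot be lowered for any blowup solution. Indeed, a bound $u\le C|x|^{-\gamma}$ with $\gamma<2/(2-m)$ keeps $u$ bounded in $L^q$ for some $q>n(2-m)/2$. This excludes blowup, by the continuation criterion of \cite{BRB}. Pointwise bounds with larger exponents were obtained in \cite{Fu} for quasilinear fully parabolic systems.

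\smallskip
(vi) We do not prove convergence to a self-similar solution without (\ref{i1}), where annular profiles would have to be considered. Nonradial blowup is outside the scope of our method.

\medskip
Section~3 contains the basic properties of solutions and two lemmas. Profiles are classified in Section~4. Theorems~\ref{thA}, \ref{thB}(ii) and \ref{thC} are proved in Sections~5, 6 and 7 respectively.

\section{Preliminary results}

A {\it weak solution} on a time interval is a distributional solution $u\ge0$ with the following properties on each compact subinterval: $u$ is bounded, $u(t)$ is weakly continuous in $L^2$, $(1+|x|^2)u(t)$ is bounded in $L^1$, and $\nabla u^m$ is square integrable in space and time. We write
$${\bf f}=\nabla u^m-u\nabla v,\qquad F=\frac1{m-1}\int u^m-\frac12\int uv,\qquad I=\int|x|^2u .$$
The next proposition gathers known facts. We refer to \cite{Sug}, \cite{BCL}, \cite{BRB} for (i), to \cite{DB} and standard parabolic regularity for (ii), and to \cite{KY} for (iii).

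\begin{prop}\label{wp}
Assume (\ref{i0}).

(i) Problem (\ref{KS}) has a unique maximal weak solution. It is radial, its mass is constant, and it is unbounded if $T<\infty$. For $0\le t_1<t_2<T$,
\begin{equation}\label{energy}
F(t_2)+\int_{t_1}^{t_2}\!\!\int_{\{u>0\}}\frac{|{\bf f}|^2}u\le F(t_1).
\end{equation}
If $m=m_c$, then
\begin{equation}\label{virial}
I'=-2\int x\cdot{\bf f}=2(n-2)F .
\end{equation}

(ii) For $t>0$, $u$ is continuous, and it is smooth where it is positive.

(iii) Under (\ref{i1}), $u(\cdot,t)$ is nonincreasing in $|x|$ for all $t<T$.
\end{prop}

As usual, the equation may be tested with Lipschitz functions of $u^m$ that vanish at $0$. Testing with $u^{q-1}$ and letting $q\to\infty$ gives $\|u(t)\|_\infty\le\|u(t_0)\|_\infty\exp\int_{t_0}^t\|u\|_\infty$. Hence, if $T<\infty$,
\begin{equation}\label{lowrate}
(T-t)\|u(t)\|_\infty\ge1,\qquad0\le t<T.
\end{equation}

Let $r=|x|$ and $z=r^n/n$. We define the mass function and the averaged mass by
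\begin{equation}\label{defw}
W(z,t)=\int_0^rs^{n-1}u(s,t)\,ds,\qquad w(r,t)=r^{-n}W .
\end{equation}
Then $W$ is continuous, $W_z=u=nw+rw_r$, and $\nabla v=-wx$. Integrating (\ref{KS}) over balls yields
\begin{equation}\label{eqW}
W_t=(nz)^{m_c}(u^m)_z+WW_z\quad\hbox{a.e.}
\end{equation}
We set $\sigma=|S^{n-1}|$, $\mu_c=M_c/\sigma$ and $\mu_0=\|u_0\|_1/\sigma$, so that $0\le W\le\mu_0$.

{\it From here to the end of Section~6 we take $m=m_c$.} A {\it subsolution} is a radial function with the regularity of a weak solution, whose mass function satisfies (\ref{eqW}) with $\le$ in place of $=$.

\begin{lem}\label{cross}
Let $W,N$ be the mass functions of $u,h$ on $[t_0,t_1]$, and let $D=W-N$.

(i) Let $u$ be a subsolution and $h$ a radial weak solution. If $D\le0$ at $t_0$, then $D\le0$ on $[t_0,t_1]$.

(ii) Let $u,h$ be radial weak solutions. If the implication
\begin{equation}\label{pattern}
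D(z_1,t)>0\quad\Longrightarrow\quad D(z_2,t)\ge0\ \hbox{ for all }z_2\ge z_1
\end{equation}
holds for every $z_1>0$ at $t=t_0$, then it does so at each $t\in[t_0,t_1]$.
\end{lem}

\proof Let $\omega=(nz)^{-m}$. Since $1<m<2$ and $W,N\le C\min(z,1)$, we have $D(t)\in L^2(\omega\,dz)$. In the situations where we use (i), the time derivatives are given by (\ref{eqW}) or by (\ref{eqW}) without its last term. Since $\nabla u^m,\nabla h^m\in L^2$, we thus have $D_t\in L^2(\omega\,dz\,dt)$; we include this in the definition of a subsolution.

Put $B=(W+N)/2$. Then $D_t\le\omega^{-1}(u^m-h^m)_z+(BD)_z$, with equality in case (ii). Let $D_\pm=\max(\pm D,0)$ and
$$e_\pm=\omega D_\pm^2,\qquad f_\pm=\pm2D_\pm(u^m-h^m)+Be_\pm .$$
Multiplying by $2\omega D_+$ and using $D_z=u-h$, we get
$$\partial_te_+\le\partial_zf_+-2\cdot1_{\{D>0\}}(u-h)(u^m-h^m)+\Bigl(B_z+\frac{mB}z\Bigr)e_+\le\partial_zf_++Ce_+ .$$
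In case (ii) the same inequality holds for $e_-$ and $f_-$, by symmetry. For a.e.\ $t$, the functions $f_\pm$ are locally absolutely continuous in $z$. They tend to $0$ as $z\to0$ and along a sequence $z\to\infty$. Integration over $(0,\infty)$ and Gronwall's lemma prove (i).

For (ii), let $P(z,t)=\int_0^ze_+$ and $Q(z,t)=\int_z^\infty e_-$. They satisfy $P_t\le f_++CP$ and $Q_t\le-f_-+CQ$. Property (\ref{pattern}) is equivalent to the vanishing of
$$\Psi(t)=\iint_{z_1<z_2}e_+(z_1,t)\,e_-(z_2,t)\,dz_1dz_2=\int_0^\infty Pe_-\,dz=\int_0^\infty e_+Q\,dz .$$
Since $f_+e_-=f_-e_+=0$, we find
$$\Psi'=\int_0^\infty(P_te_-+e_+Q_t)\,dz\le2C\Psi ,$$
and (ii) follows.\qed

The second lemma reduces bounds on $u$ to bounds on its averages.

\begin{lem}\label{Linf}
For $t_1<T$, let $\Lambda=\sup\{W(z,t)/z;\ z>0,\ t\le t_1\}$. Then, with $C=C(n,\mu_0)$,
$$\|\nabla v(t)\|_\infty\le C\Lambda^{1-1/n},\qquad \|u(t)\|_\infty\le\max\bigl(2\|u_0\|_\infty,C\Lambda\bigr),\qquad0\le t\le t_1 .$$
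\end{lem}

\proof The first bound follows from $|\nabla v|=W(nz)^{-1+1/n}$ and $W\le\mu_0^{1/n}(\Lambda z)^{1-1/n}$. Call its right-hand side $b$.

Let $L=\sup_{t\le t_1}\|u(t)\|_\infty$, and suppose $L\ge2\|u_0\|_\infty$. For $l\ge L/2$, put $\psi=(u-l)_+$ and $a(l)=\sup_{t\le t_1}|\{u(t)>l\}|$. Testing with $\psi$ and using Young's inequality gives
$$\frac d{dt}\int\psi^2+cL^{m-1}\int|\nabla\psi|^2\le Cb^2L^{3-m}a(l).$$
By the Sobolev and H\"older inequalities, $\int\psi^2\le Ca(l)^{2/n}\int|\nabla\psi|^2$. Since $\psi(0)=0$ and $4-2m=4/n$, we deduce
$$(l'-l)^2a(l')\le\sup_{t\le t_1}\int\psi^2\le Cb^2L^{4/n}a(l)^{1+2/n},\qquad l'>l\ge L/2 .$$
Stampacchia's iteration lemma yields $a(L/2+d)=0$, where
$$d^2=Cb^2L^{4/n}a(L/2)^{2/n}\le Cb^2L^{2/n}.$$
Here we used $a(L/2)\le2\|u_0\|_1/L$. Thus $L\le2d$, so $L^{1-1/n}\le Cb$, which means $L\le C\Lambda$.\qed

\section{Profiles: proof of Theorem \ref{thB}(i)}

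Let $k=1/(m-1)=n/(n-2)$ and $\gamma(p)=(p_+/(k+1))^k$, a $C^1$ function. For $A>0$, let $p=p_A$ solve
\begin{equation}\label{ode}
p''+\frac{n-1}rp'=1-U,\qquad U=\gamma(p),\qquad U(0)=A,\quad p'(0)=0 .
\end{equation}
Let $\mathcal A$ be the set of $A$ for which $p_A$ has a zero, and let $R_A$ be the first zero.

If $U$ is a profile, then $U^m$ is Lipschitz continuous, and $p=(k+1)U^{1/k}$ solves (\ref{ode}) in the ball $\{U>0\}$. So $U(0)\in\mathcal A$. Conversely, for $A\in\mathcal A$, the function $U_A=\gamma(p_A)1_{\{r<R_A\}}$ is a profile, its monotonicity being checked in Step~1 below. We denote its mass function by $\Phi_A$, and we set $\xi_A=R_A^n/n$ and $\mu_A=\Phi_A(\xi_A)$. Then $\Phi_A$ is concave and $C^1$, with $\Phi_A'(0)=A$, so that
\begin{equation}\label{Phi}
\mu_A\min(\xi/\xi_A,1)\le\Phi_A(\xi)\le\min(A\xi,\mu_A).
\end{equation}
Theorem~\ref{thB}(i), with $M^*=\sigma\mu_{A_*}$, is contained in the following statement.

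\begin{prop}\label{prof}
We have $\mathcal A=[A_*,\infty)$ for some $A_*>0$. The map $A\mapsto\mu_A$ is continuous and strictly decreasing. As $A\to\infty$, $\mu_A\to\mu_c$ and $\xi_A\to0$.
\end{prop}

\proof
\step1{$\mathcal A$ is closed and contains all large $A$} Let
$$H(p)=p\Bigl(\frac U{k+1}-1\Bigr),\qquad E=\frac12p'^2+H(p),$$
so that $E'=-(n-1)p'^2/r$. At a zero of $p$ we have $E\ge0$. Therefore
\begin{equation}\label{trap}
p>0\hbox{ on }[0,r_0]\quad\hbox{and}\quad E(r_0)<0\qquad\hbox{for some }r_0\ge0
\end{equation}
implies $A\notin\mathcal A$.

Suppose that (\ref{trap}) fails. As long as $p>0$, we then have $U\ge k+1$ at every critical point, hence $p''<0$ there. Consequently $A\ge k+1$, and $p'<0$ for $r>0$ as long as $p>0$. If $p$ never vanished, it would decrease to a limit $l\ge0$ with $H(l)\ge0$, so $\gamma(l)\ne1$. Then $p'=r^{1-n}\int_0^rs^{n-1}(1-U)\,ds$ would be unbounded, contradicting $E\le E(0)$. So $A\notin\mathcal A$ is equivalent to (\ref{trap}), which is an open condition.

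Next, $\theta(x)=p_A(\sqrt{k+1}\,A^{-1/n}x)/p_A(0)$ solves
$$\Delta\theta+\theta_+^k=1/A,\qquad\theta(0)=1.$$
As $A\to\infty$, $\theta$ converges in $C^1_{loc}$ to the Lane-Emden function of index $k$. The latter has a first zero, which is simple, and it generates the steady states of mass $M_c$. Hence large $A$ belong to $\mathcal A$, $A\xi_A$ has a finite limit, and $\mu_A\to\mu_c$.

\step2{A Pohozaev inequality} Fix $A\in\mathcal A$ and write $R=R_A$. The function $P=2r^nE+(n-2)r^{n-1}pp'$ satisfies
$$P'=r^{n-1}p\Bigl(\frac{n-2}{n-1}U-(n+2)\Bigr).$$
The last factor is decreasing on $(0,R)$, so $P\ge\min(P(0),P(R))=0$ there. It follows that
\begin{equation}\label{Y}
Y:=p'^2+pU-2p+(n-2)\frac{pp'}r=r^{-n}P+\frac{pU}{n-1}>0\quad\hbox{on }(0,R).
\end{equation}

\step3{The linearized equation} Let $\phi$ be the derivative of $p$ with respect to $p(0)$. It satisfies $(r^{n-1}\phi')'=-r^{n-1}\gamma'(p)\phi$ and $\phi(0)=1$, where $\gamma'(p)=kU/p$ on $[0,R)$. We claim that
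\begin{equation}\label{claim}
\phi'(R)>0,\qquad\hbox{and}\qquad\phi(R)<0\ \hbox{ if }p'(R)=0 .
\end{equation}
We have
$$(r^nU)'=r^{n-1}\gamma'(p)\bigl(rp'+(n-2)p\bigr),\qquad\bigl(rp'+(n-2)p\bigr)'=r(1-U).$$
Using these, one checks by differentiation that
\begin{equation}\label{g}
g(r):=\int_0^rs^n\phi'(s)\,ds=r^nU\phi+r^{n-1}\phi'\bigl(rp'+(n-2)p\bigr).
\end{equation}
On $(0,R)$, set
$$\Gamma=r^{n+3}U\Bigl(\frac g{r^{n+2}U}\Bigr)'=r^{n+1}\phi'-\Bigl(n+2+\frac{krp'}p\Bigr)g .$$
Then $\Gamma(0)=0$, and (\ref{g}), (\ref{ode}) give
$$\Gamma'=-\frac{kr}p\,g-k\Bigl(\frac{rp'}p\Bigr)'g=\frac{krY}{p^2}\,g .$$
For small $r>0$ we have $\phi'<0$, hence $g<0$. As long as $g<0$, (\ref{Y}) shows that $\Gamma$ is negative and decreasing, so that $g/(r^{n+2}U)$ decreases. Therefore $g<0$ on the whole of $(0,R)$, and $\Gamma$ is negative and decreasing there.

By (\ref{g}), $g(R)=R^np'(R)\phi'(R)$. If $p'(R)<0$, this gives $\phi'(R)\ge0$. If $p'(R)=0$, then $g(R)=0$, so $R^n\phi'(R)=g'(R)\ge0$.

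Suppose that $\phi'(R)=0$. Then $g=o(R-r)$ as $r\to R$. The zero of $p$ at $R$ has order one or two, because $p''(R)=1$ when $p'(R)=0$. Thus $|p'|/p\le C/(R-r)$ and $\Gamma\to0$ as $r\to R$. This is impossible, so $\phi'(R)>0$.

Now assume $p'(R)=0$. Let $\Xi(r)=\int_0^r(1+(k-1)U)s^{n-1}ds$, and note that $\Delta p+\gamma'(p)p=1+(k-1)U$. Green's formula and $g(0)=g(R)=0$ yield
$$0=\int_0^R\Xi'\phi\,dr=\Xi(R)\phi(R)-\int_0^Rr^{-n}\Xi\,g'\,dr=\Xi(R)\phi(R)+\int_0^R(r^{-n}\Xi)'g\,dr .$$
Both factors in the last integral are negative, since $U$ decreases. This completes the proof of (\ref{claim}).

\step4{Conclusion} Let $A\in\mathcal A$. If $p_A'(R_A)<0$, a neighborhood of $A$ lies in $\mathcal A$.

If $p_A'(R_A)=0$, then by (\ref{claim}) we have $p_{A'}(R_A)<0$ for $A'>A$ close to $A$. So $A'\in\mathcal A$, and $R_{A'}\to R_A$ as $A'\downarrow A$. On the other hand, for a small $\delta>0$ and $A'<A$ close to $A$, the function $p_{A'}$ is positive on $[0,R_A+\delta]$ and has a positive derivative at $R_A+\delta$. By Step~1, such $A'$ are not in $\mathcal A$.

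Since $\mathcal A$ is closed, it follows that $\mathcal A=[A_*,\infty)$, that the zero $R_A$ is simple for $A>A_*$, and that $\mu_A$ is continuous on $\mathcal A$. For $A>A_*$, the derivative of $\mu_A$ with respect to $p(0)$ is
$$\int_0^R\gamma'(p)\phi\,r^{n-1}dr=-R^{n-1}\phi'(R)<0 .$$
The proposition is proved.\qed

\section{Type I estimate: proof of Theorem \ref{thA}}

By Proposition~\ref{prof}, we may fix $A\in\mathcal A$ so large that
\begin{equation}\label{choice}
\mu_A/\xi_A\ge2T\|u_0\|_\infty .
\end{equation}
We have $\mu_A>\mu_c$. For $t<\tau$, let $S_\tau(z,t)=\Phi_A(z/(\tau-t))$. This is the mass function of the solution (\ref{ss}) with profile $U_A$ and blowup time $\tau$.

\begin{rem}\label{remJ}\rm
Let $Z$ be the inverse of $\Phi_A$ on $(0,\mu_A)$. Where $0<W<\mu_A$, define
$$J=w_r+\frac{nw}r\Bigl(1-\frac{Z(W)}{WZ'(W)}\Bigr),\qquad\Theta=t+\frac z{Z(W)} .$$
Since $W=r^nw$, the function $J$ has the form (\ref{Jgen}). We have $\Theta_z=-rzZ'(W)Z(W)^{-2}J$, and $\Theta<\tau$ is equivalent to $W>S_\tau$. Property (\ref{Jint}) below thus says that $J\ge0$ a.e.\ where $\Theta<2T$. We prove it directly in this integrated form, because $u$ need not be differentiable at the boundary of its support.
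\end{rem}

\noindent{\sc Proof of Theorem \ref{thA}.}

\step1{The sign of $J$} We claim that, for $0\le t<T$, $t<\tau\le2T$ and $z_1>0$,
\begin{equation}\label{Jint}
W(z_1,t)>S_\tau(z_1,t)\quad\Longrightarrow\quad W(z,t)\ge S_\tau(z,t)\ \hbox{ for all }z\ge z_1 .
\end{equation}
By Lemma~\ref{cross}(ii), it is enough to consider $t=0$. By (\ref{Phi}) and (\ref{choice}),
$$S_\tau(z,0)\ge\min(\|u_0\|_\infty z,\mu_A),\qquad\hbox{while}\qquad W(z,0)\le\|u_0\|_\infty z .$$
So $W(z_1,0)>S_\tau(z_1,0)$ forces $W(z_1,0)>\mu_A$. Since $W$ is nondecreasing in $z$ and $S_\tau\le\mu_A$, the claim follows.

\step2{Collapse of a supercritical mass} We show that there is $C_1>0$ such that, for all $\rho>0$ and $t_1\in[0,T)$,
\begin{equation}\label{collapse}
W(\rho,t_1)\ge\mu_A\quad\Longrightarrow\quad T-t_1\le C_1\rho .
\end{equation}
By a time shift and (\ref{scal}), we may assume $t_1=0$ and $\rho=1$.

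Let $h$ solve the porous medium equation $h_t=\Delta h^m$ with $h(\cdot,0)=\mu_A1_{\{1<z<2\}}$, and let $N$ be its mass function. Then $h$ is a subsolution and $N(\cdot,0)\le W(\cdot,0)$. The function $h$ conserves mass, is continuous for $t>0$, and satisfies $h(0,t_2)>0$ for some $t_2>0$ (see \cite[Chapter~9]{Vaz}).

Fix $A'>A$, so that $\mu_{A'}<\mu_A$. There is $c>0$ such that $N(z,t_2)\ge\min(cz,\mu_{A'})$ for all $z$. By (\ref{Phi}),
$$N(z,t_2)\ge\Phi_{A'}\bigl(z/(C_1-t_2)\bigr),\qquad C_1:=t_2+A'/c .$$
Suppose that $T>C_1$. Applying Lemma~\ref{cross}(i) first on $[0,t_2]$ and then after $t_2$, we get
$$W(z,t)\ge\Phi_{A'}\bigl(z/(C_1-t)\bigr),\qquad t_2\le t<C_1 .$$
Hence $\|u(t)\|_\infty\ge A'/(C_1-t)$, which contradicts $T>C_1$. This proves (\ref{collapse}).

\step3{Proof of (i)} Let $z_1>0$ and $t<T$ be such that $\ell:=W(z_1,t)/z_1>A/(T-t)$. Set $\tau=t+2A/\ell$. Then $\tau\le2T$, and by (\ref{Phi}),
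$$S_\tau(z_1,t)\le\ell z_1/2<W(z_1,t).$$
By (\ref{Jint}), $W(\rho,t)\ge\mu_A$ for $\rho=\max(z_1,\xi_A(\tau-t))$. Since $z_1\le\mu_0/\ell$, we have $\rho\le\max(\mu_0,2A\xi_A)/\ell$. Then (\ref{collapse}) gives $\ell\le C/(T-t)$.

We have shown that $W/z\le C/(T-t)$ everywhere. Lemma~\ref{Linf} now yields
\begin{equation}\label{typeI}
\|u(t)\|_\infty\le\frac{C_0}{T-t},\qquad\|\nabla v(t)\|_\infty\le\frac C{(T-t)^{1-1/n}} .
\end{equation}
Together with (\ref{lowrate}), this proves (i).

\step4{Proof of (ii)} For $\varphi\in C_c^2(\R^n)$, (\ref{typeI}) implies
$$\Bigl|\frac d{dt}\int u\varphi\Bigr|=\Bigl|\int u^m\Delta\varphi+u\nabla v\cdot\nabla\varphi\Bigr|\le C_\varphi(T-t)^{-1+1/n}.$$
The right-hand side is integrable, so the limit measure $\nu$ exists.

Since $u$ is unbounded, Lemma~\ref{Linf} provides $t_j\to T$ and $z_j>0$ with $W(z_j,t_j)/z_j\to\infty$. In particular $z_j\to0$. Fix $\tau\in(T,2T]$. As $S_\tau\le Az/(\tau-T)$ for $t<T$, we may apply (\ref{Jint}) at $(z_j,t_j)$ for large $j$. For each $r>0$ this gives
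$$\nu(\overline B_r)\ge\sigma\limsup_{j\to\infty}W(r^n/n,t_j)\ge\sigma\,\Phi_A\Bigl(\frac{r^n}{n(\tau-T)}\Bigr).$$
Letting $\tau\to T$ and then $r\to0$, we obtain $M_T\ge\sigma\mu_A>M_c$.\qed

\section{Self-similar behavior: proof of Theorem \ref{thB}(ii)}

We keep $A$ and $C_0$ from Section~5 and put $\mu_T=M_T/\sigma$. Under (\ref{i1}), $W$ is concave in $z$.

\step1{Two estimates} We first integrate $J\ge0$ from the center. Let $t$ be close to $T$, and let $\tau$ be slightly larger than $t+A/\|u(t)\|_\infty$. Then $\tau\le2T$ by (\ref{lowrate}). Since $W/z\to\|u(t)\|_\infty$ as $z\to0$, we have $W>S_\tau$ for small $z>0$. By (\ref{Jint}), letting $\tau$ decrease,
\begin{equation}\label{center}
W(z,t)\ge\Phi_A\bigl(\|u(t)\|_\infty\,z/A\bigr),\qquad z\ge0 .
\end{equation}

Next we locate the collapsing mass. Since $(u^m)_z\le0$, (\ref{eqW}) gives $W_t\le\mu_0W_z$. So, for each $z>0$, the function $W(z+\mu_0(T-t),t)$ is nonincreasing in $t$. Its limit as $t\to T$ is at least $\mu_T$. Hence $W(\mu_0(T-t),t)\ge\mu_T$. Conversely, $\limsup_{t\to T}W(\xi(T-t),t)\le\nu(\overline B_r)/\sigma$ for all $\xi,r>0$. Therefore
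\begin{equation}\label{neck}
\lim_{t\to T}W\bigl(\xi(T-t),t\bigr)=\mu_T\qquad\hbox{for every }\xi\ge\mu_0 .
\end{equation}

\step2{Compactness} Let $\mathcal K$ be the set of radial, nonincreasing weak solutions $\tilde u$ on $(-\infty,0)$ such that
$$\tilde u\le C_0/|t|,\qquad\|\tilde u(t)\|_1=M_T,\qquad\tilde u(\cdot,t)=0\ \hbox{ for }z>\mu_0|t| .$$
This set is invariant under (\ref{scal}). Given $\lambda_j\to0$, let
$$u_j(x,t)=\lambda_ju(\lambda_j^{1/n}x,T+\lambda_jt).$$
These solutions have fixed mass and satisfy $u_j\le C_0/|t|$. Testing with $u_j^m$ gives
$$\frac1{m+1}\frac d{dt}\int u_j^{m+1}+\int|\nabla u_j^m|^2=\frac m{m+1}\int u_j^{m+2}.$$
So $\nabla u_j^m$ is bounded in $L^2$ on compact subintervals of $(-\infty,0)$. By (\ref{eqW}), the mass functions $W_j$ have time derivatives bounded in $L^2_{loc}$. They are also uniformly Lipschitz in $z$ on such subintervals, hence equicontinuous.

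A subsequence of $W_j$ thus converges locally uniformly. By concavity, $u_j(\cdot,t)$ converges a.e.\ for every $t<0$. As $\nabla v_j=-w_jx$, we can pass to the limit in the equation. By (\ref{neck}), the limit belongs to $\mathcal K$. The same argument shows that $\mathcal K$ is sequentially compact for this convergence.

\step3{The set $\mathcal K$ has a single element} For $\tilde u\in\mathcal K$, define
$$\mathcal E[\tilde u](t)=|t|^{1-2/n}F(t)-\frac1{2n}|t|^{-2/n}I(t).$$
It satisfies $\mathcal E[\tilde u_\lambda](t)=\mathcal E[\tilde u](\lambda t)$. It is bounded on $\mathcal K$ and passes to the limit under the convergence of Step~2, thanks to the bounds on $\tilde u$ and on its support. By (\ref{energy}) and (\ref{virial}), in the sense of distributions,
\begin{align*}
\frac{d\mathcal E}{dt}&\le-|t|^{1-2/n}\Bigl(\int_{\{\tilde u>0\}}\frac{|{\bf f}|^2}{\tilde u}+\frac{I'}{n|t|}+\frac I{n^2t^2}\Bigr)\\
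&=-|t|^{1-2/n}\int_{\{\tilde u>0\}}\frac1{\tilde u}\Bigl|{\bf f}-\frac{x\tilde u}{n|t|}\Bigr|^2 .
\end{align*}

Suppose that $\mathcal E[\tilde u]$ is constant. Then ${\bf f}=x\tilde u/(n|t|)$ a.e., so the mass function satisfies $|t|\tilde W_t=z\tilde W_z$ and depends only on $z/|t|$. Thus $\tilde u$ is of the form (\ref{ss}), with blowup time $0$ and a profile of mass $M_T$. By Theorem~\ref{thB}(i), there is at most one such solution. We call it $u^*$.

Now let $\tilde u\in\mathcal K$ be arbitrary. The monotone function $\mathcal E[\tilde u]$ has finite limits at $-\infty$ and at $0$. Along suitable sequences $\lambda\to\infty$ and $\lambda\to0$, the solutions $\tilde u_\lambda$ converge to elements of $\mathcal K$ for which $\mathcal E$ is constant and equal to these respective limits. Both elements must be $u^*$. So the two limits agree, $\mathcal E[\tilde u]$ is constant, and $\tilde u=u^*$.

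\step4{Conclusion} By Step~2, $\mathcal K$ is not empty. Hence a profile $U=U_B$ of mass $M_T$ exists, and $M_T\le M^*$. Steps~2 and 3 also show that
$$W\bigl(\xi(T-t),t\bigr)\to\Phi_B(\xi)\quad\hbox{as }t\to T,\qquad\xi\ge0 .$$
Since these functions are concave and $\Phi_B$ is $C^1$, the limit (\ref{cv1}) holds at every $y\ne0$.

Let $b$ be a limit point of $(T-t)\|u(t)\|_\infty$ as $t\to T$. The convergence for $y\neq0$ gives $b\ge B$. By (\ref{center}), $\Phi_B(\xi)\ge\Phi_A(b\xi/A)$, and comparing slopes at $\xi=0$ gives $b\le B$. So (\ref{cv1}) holds at $y=0$ as well. The convergence is uniform, because the functions are monotone in $|y|$ and $U$ is continuous with compact support.

It remains to prove (\ref{cv2}). By Theorem~\ref{thA}(ii) and concavity, $W(\cdot,t)$ converges on $(0,\infty)$ to a concave function. Hence $\nu=M_T\delta_0+u_T$ with $u_T\in L^1$, and $u(t)\to u_T$ a.e. We have $u\le\mu_0/z$, and $I(t)$ is bounded by (\ref{energy}), (\ref{virial}). So $u(t)\to u_T$ in $L^1(\{|x|>\delta\})$ for every $\delta>0$.

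On the support of the self-similar term, the left-hand side of (\ref{cv2}) tends to $0$ in $L^1$, by (\ref{cv1}). The mass of $u(t)$ in the rest of $B_\delta$ therefore tends to $\nu(B_\delta)-M_T=\|u_T\|_{L^1(B_\delta)}$. Letting $\delta\to0$ proves (\ref{cv2}).\qed

\section{Upper estimate: proof of Theorem \ref{thC}}

Now $1<m<m_c$. Set $\beta=2-m\in(2/n,1)$ and $\alpha=2/\beta<n$. We shall prove that
$$J=w_r+\eps rw^{3-m}\le0$$
for a small $\eps>0$. With $\rho=r^2$ and $g=w^{-\beta}$, this reads $g_\rho\ge\kappa$, where $\kappa=\beta\eps/2$. We also write
$$X=-\frac{rw_r}w=\frac{\alpha\rho g_\rho}g,\qquad\hbox{so that}\qquad u=(n-X)w .$$
By Proposition~\ref{wp} and $u(0,t)>0$, the function $g_\rho$ is continuous on $[0,\infty)\times(0,T)$. Moreover, $g$ is smooth in $(\rho,t)$ where $X<n$, up to $\rho=0$.

\step1{Initial time and spatial infinity} Let $\tilde\Delta$ be the radial Laplacian in $n+2$ variables. Where $u>0$, the function $\eta=-u_r/r\ge0$ solves
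$$\eta_t=\tilde\Delta(mu^{m-1}\eta)+r^{-1}(r^2w\eta)_r+2u\eta .$$
If $\eta(0,T/2)=0$, the strong maximum principle would make $u(\cdot,T/2)$ constant on its positivity set. This is impossible for a nontrivial, continuous, integrable function. So $u_{rr}(0,T/2)<0$. Together with the monotonicity of $u$, this gives $g_\rho(\cdot,T/2)>0$ on $[0,\infty)$.

Next, $g/\rho\ge\mu_0^{-\beta}r^{n\beta-2}\to\infty$ as $r\to\infty$. By monotonicity and the bound on the second moment, $X=n-r^nu/W\to n$ as $r\to\infty$, locally uniformly in $t<T$. Hence $g_\rho\to\infty$ as $\rho\to\infty$, with the same uniformity.

\step2{The equation for $g$} Where $u>0$, (\ref{eqW}) takes the form $w_t=mu^{m-1}\tilde\Delta w+uw$. Since $\tilde\Delta=4\rho\partial_\rho^2+2(n+2)\partial_\rho$, we obtain
\begin{equation}\label{eqg}
g_t=g^{1-1/\beta}\bigl[4a(X)\rho g_{\rho\rho}+b(X)g_\rho-\beta(n-X)\bigr],
\end{equation}
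where
$$a(X)=m(n-X)^{m-1},\qquad b(X)=2a(X)\bigl(n+2-(1+\beta)X\bigr).$$
As $\alpha<n$, the constant $C_2=\max_{[0,\alpha]}\bigl(|b|/\beta+\alpha|b'|\bigr)$ is finite. By Step~1, we can choose $\kappa>0$ such that
$$\kappa<\inf g_\rho(\cdot,T/2),\qquad C_2\kappa<(m-1)(n-\alpha).$$

\step3{Maximum principle} Suppose that $g_\rho$ reaches the value $\kappa$ in $[0,\infty)\times(T/2,T)$. By Step~1, it does so for a first time $t_1$, at some $\rho_1\ge0$.

As in \cite{SW}, we control the coefficients at this point by integrating from the center. Since $g_\rho(\cdot,t_1)\ge\kappa$, we have $g(\rho_1,t_1)>\kappa\rho_1$. Hence $0\le X<\alpha<n$ at $(\rho_1,t_1)$. In particular, $g$ is smooth near this point, and $g_{\rho t}\le0$ there.

If $\rho_1>0$, then $g_{\rho\rho}=0$ and $g_{\rho\rho\rho}\ge0$. If $\rho_1=0$, then $g_{\rho\rho}\ge0$, and its coefficient in the $\rho$-derivative of (\ref{eqg}) is positive. In both cases $X_\rho=(\alpha-X)\kappa/g$. Differentiating (\ref{eqg}) and using $g^{-1/\beta}=w$, we get
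\begin{align*}
g_{\rho t}&\ge\kappa w\Bigl[\Bigl(1-\frac1\beta\Bigr)\bigl(b(X)\kappa-\beta(n-X)\bigr)+(\alpha-X)\bigl(b'(X)\kappa+\beta\bigr)\Bigr]\\
&\ge\kappa w\bigl[(m-1)(n-\alpha)-C_2\kappa\bigr]>0 .
\end{align*}
This is a contradiction.

\step4{Conclusion} We have shown that $g_\rho>\kappa$ for $T/2\le t<T$. Integrating in $\rho$ gives
$$w(r,t)^{-\beta}\ge w(0,t)^{-\beta}+\kappa r^2 .$$
Since $u\le nw$, with equality at $r=0$, this is (\ref{upper}).

Away from the origin, $u$ and $\nabla v$ remain bounded. So $\int u\varphi$ is Lipschitz in time for $\varphi\in C_c^2(\R^n\setminus\{0\})$, and $u(t)$ converges weakly there as $t\to T$. By monotonicity in $r$, it converges a.e. Since $|x|^{-\alpha}$ is locally integrable, dominated convergence completes the proof.\qed

\end{document}
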